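\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\id}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\di}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{note}{Note}

\title{Coarsening in the zero-range process with random rates:\\ Poisson limits for the condensate in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In a zero-range process with i.i.d.\ site rates, the mass above a critical density escapes from every finite region. Physicists have predicted since 1996 how it collects in ever larger and sparser piles, but the rigorous results on this coarsening have been bounds for a totally asymmetric model on the line. We find its scaling limit in every dimension, with and without drift, for rates with a power-law tail at their minimum. The proof has two steps. First we reduce the particle system to a competition between linear growth processes with independent random rates, handicapped by the travel times of a random walk. Then we resolve this competition in a critical window by a Poisson limit. We obtain (a) an explicit Poisson limit for the piles in dimensions $d\ge2$, with a logarithmic correction to their size for driftless jumps in the plane, (b) the limiting mass and flux profiles on the line, and (c) a Weibull limit law for a tagged particle in the exclusion process with random jump rates.
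\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}
\subsection{Motivation}

Put a queue of particles at every site of $\Z^d$, and give each site a server whose speed is drawn once from a distribution on $(c,1]$. A served particle jumps to a nearby site and joins the queue there. A stationary flow cannot run faster than $c$. If servers with speed close to $c$ are rare, such a flow holds at most a finite density $\rho_c$ of particles, and any surplus must pile up at slow sites. The piles interact strongly, because each is fed by what the others release, and every pile eventually loses its mass to slower sites. We ask how large the piles are at time $t$, and which sites carry them.

This form of Bose--Einstein condensation was found by Benjamini, Ferrari and Landim~\cite{BFL}, Evans~\cite{Evans}, and Krug and Ferrari~\cite{KF}. Suppose that speeds below $c+s$ have probability of order $s^\alpha$. For driven systems on the line, piles of size $t^{\alpha/(\alpha+1)}$ were predicted in \cite{KF}, see also \cite{Krug,JB}. Barma and Jain~\cite{BJ} gave a heuristic treatment of the symmetric case, and Godr\`eche and Luck~\cite{GL} studied the mean-field model. The escape of mass and the hydrodynamic limit have been proved in various settings \cite{AFGL,FS,BMRS17,BMRS20}, but these results do not give the scale of the piles. The closest earlier results are those of Sepp\"al\"ainen and Krug~\cite{SK} and of Grigorescu, Kang and Sepp\"al\"ainen~\cite{GKS}. They treat totally asymmetric jumps on $\Z$ with one server per site, where a last-passage representation is available, and confirm the exponent through upper and lower bounds. To the best of our knowledge no limit law was known even in that case, and the exponent had not been proved in any other.

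A heuristic calculation in the simplest case shows what to expect. Let all particles jump one step to the right, let $r_y$ be the speed at $y$, and let $\theta>0$ be the surplus density. By time $t$ a site $y\le0$ releases at most about $r_yt$ particles, and each site between $y$ and the origin adds at most its surplus. If the best of these bounds is attained, the number of particles that have left the origin is
\begin{equation}\label{eq:heur}
J_0(t)\approx\min_{y\le0}\big(r_yt+\theta|y|\big).
\end{equation}
If $\pr(r_0\le c+s)\sim\kappa s^\alpha$ and $w=t^{\alpha/(\alpha+1)}$, this gives
\[
\pr\big(J_0(t)-ct>zw\big)\approx\prod_{0\le k\le zw/\theta}\pr\Big(r_0>c+\frac{zw-\theta k}{t}\Big)\longrightarrow\exp\Big(-\frac{\kappa z^{\alpha+1}}{(\alpha+1)\theta}\Big).
\]

Formula \eqref{eq:heur} describes growth processes with i.i.d.\ rates, in which a better rate is paid for by a larger handicap. Mailler, M\"orters and Senkevich~\cite{MMS}, building on~\cite{DMM}, developed a two-step method for competitions of this kind in networks and branching processes. One first decouples the growth processes while keeping some control of their starting times. One then proves a Poisson limit for the few competitors in a moving window, and shows that the others do not matter. We carry this method over to the zero-range process. Their decoupling is an embedding into continuous time, which does not make our piles independent. We replace it by a comparison argument, which proves a version of \eqref{eq:heur} for general jumps and in every dimension. The distance $|y|$ becomes the time a random walk takes to reach $y$, and the minimum is over stopping rules.

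\subsection{Our framework and principal results}

Let $\eta_x(t)$ be the number of particles at $x\in\Z^d$ at time $t$. A particle jumps from $x$ to $x+z$ at rate $r_x\,g(\eta_x(t))\,p(z)$. Let $J_x(t)$ be the number of jumps from $x$ up to time $t$. We make four assumptions.

\begin{description}
\item[(A1) Rates.] The $r_x$ are i.i.d.\ in $(c,1]$ with $c>0$, and $\pr(r_0\le c+s)\sim\kappa s^\alpha$ as $s\downarrow0$, for some $\kappa>0$ and $\alpha>1$.
\item[(A2) Interaction.] The function $g\colon\{0,1,\dots\}\to[0,1]$ is non-decreasing, $g(0)=0<g(1)$, and $\sup_nn(1-g(n))<\infty$.
\item[(A3) Jumps.] The probability distribution $p$ has finite support, which generates the group $\Z^d$, and $p(0)=0$. If $d=1$, the support lies in $\{-1,1\}$.
\end{description}
For $\beta\in[0,1)$ let $\pi_\beta(n)$ be the distribution proportional to $\beta^n/(g(1)\cdots g(n))$, and let $R(\beta)$ be its mean. Given the rates, $\bigotimes_x\pi_{\phi/r_x}$ is invariant for each constant $\phi\in[0,c]$. The critical density is $\rho_c=\E R(c/r_0)$, which is finite by Lemma~\ref{lem:aux}.
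\begin{description}
\item[(A4) Initial state.] The $\eta_x(0)$ are i.i.d., independent of the rates, with a finite exponential moment and with mean $\rho>\rho_c$. We put $\theta=\rho-\rho_c$.
\end{description}
The measure $\pr$ averages over the rates, the initial state and the dynamics.

Let $v$ and $\Sigma$ be the mean and covariance matrix of $p$. The walk with steps $p$ is transient unless $d\le2$ and $v=0$. Let $\gamma$ be the probability that it never returns to its start. Define
\[
\Gamma=\begin{cases}
1/\gamma&\text{if the walk is transient},\\[1mm]
\dfrac{\alpha\log t}{2\pi(\alpha+1)\sqrt{\det\Sigma}}&\text{if $d=2$, $v=0$},\\[3mm]
\frac12(2t)^{\alpha/(2\alpha+1)}&\text{if $d=1$, $v=0$},
\end{cases}
\]
and
\begin{equation}\label{eq:scales}
m=(t/\Gamma)^{\frac{\alpha}{\alpha+1}},\qquad w=m\Gamma,\qquad h=\frac wt=m^{-1/\alpha}.
\end{equation}
Here $m$ is the size of a pile and also the volume per pile, $w$ is the order of $J_x(t)-ct$, and $h$ is the width of the window of relevant rates. Let $\Pi=\sum_i\delta(u_i,s_i)$ be a Poisson process on $\R^d\times[0,\infty)$ with intensity $\kappa\alpha s^{\alpha-1}\,\di u\,\di s$, where $\delta$ denotes a Dirac mass, and put
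\[
a=\Big(\frac{(\alpha+1)\theta}{\kappa}\Big)^{\frac1{\alpha+1}}.
\]

\begin{theo}[Poisson limit]\label{theo:main}
Assume {\bf (A1-4)} and $d\ge2$. As $t\to\infty$, the point process
\[
\Xi_t=\sum_{x\colon\eta_x(t)>0}\delta\Big(\frac{x}{m^{1/d}},\frac{r_x-c}{h},\frac{\eta_x(t)}{m}\Big)
\]
converges vaguely in distribution on $\R^d\times[0,\infty]\times(0,\infty]$ to $\sum_{i\colon s_i<a}\delta(u_i,s_i,a-s_i)$.
\end{theo}

\begin{note}
The second coordinate is compactified. The theorem therefore also says that sites with rates outside the window carry no pile of order $m$.
\end{note}

\begin{cor}[Limits of pile characteristics]\label{cor:main}
Assume {\bf (A1-4)} and $d\ge2$, and let $t\to\infty$.
\begin{enumerate}[(i)]
\item $(J_0(t)-ct)/w\to a$ in probability.
\item For $z>0$ we have $\E[\eta_0(t)\id\{\eta_0(t)>zm\}]\to\theta\,\pr(aB>z)$, where $B$ has the $\mathrm{Beta}(2,\alpha)$ distribution.
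\end{enumerate}
\end{cor}

Letting $z\downarrow0$ in (ii) shows that the piles of order $m$ account for the whole surplus $\theta$.

On the line each pile is affected by its neighbours, and the flux stays random. By reflection we may assume $v\ge0$. If $v>0$, put
\[
\cW(u)=\min_{i\colon u_i\le u}\big(s_i+\theta(u-u_i)\big),
\]
and let $\mathcal M$ be the atomic measure given by the downward jumps of $\cW$. If $v=0$, let $\Phi$ be the greatest convex function on $\R$ lying below all the points $(u_i,s_i+2\theta u_i^2)$. It is piecewise linear, and we put $\cW(u)=\Phi(u)-2\theta u^2$ and $\mathcal M=\frac14\Phi''$, which is again an atomic measure.

\begin{theo}[Scaling limit on the line]\label{theo:line}
Assume {\bf (A1-4)}, $d=1$ and $v\ge0$. As $t\to\infty$, jointly in distribution,
\[
\frac{J_{\lfloor um\rfloor}(t)-ct}{w}\Longrightarrow\cW(u)
\qquad\text{and}\qquad
\frac1m\sum_x\eta_x(t)\,\delta\Big(\frac xm\Big)\Longrightarrow\rho_c\,\di u+\mathcal M .
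\]
The first limit holds for each $u$ and in $L^1_{\rm loc}(\R)$, and the second in the vague topology. If $v>0$, then moreover $\sum_{x\colon\eta_x(t)>0}\delta(x/m,\eta_x(t)/m)$ converges vaguely in distribution on $\R\times(0,\infty]$ to the point process of positions and sizes of the atoms of $\mathcal M$.
\end{theo}

\begin{note}
For $d=1$ and $v=0$ we locate the atoms on the scale $m$, but we do not prove that each of them sits on a single site.
\end{note}

\section{Examples and applications}

\subsection{The exclusion process with random jump rates}

Let cars occupy sites $\cdots<\sigma_0<\sigma_1<\cdots$ of $\Z$. Car $i$ moves one step to the right at rate $r_i$ when that site is free. The gaps $\sigma_{i+1}-\sigma_i-1$ form a totally asymmetric zero-range process with $g(n)=\id\{n\ge1\}$, and $J_0(t)$ is the displacement of car~$0$. Here $\rho_c=\E[c/(r_0-c)]$ and $m=w=t^{\alpha/(\alpha+1)}$. The event $\{\cW(0)>z\}$ says that $\Pi$ has no point in a triangle of intensity $(z/a)^{\alpha+1}$. Theorem~\ref{theo:line} thus gives the following.

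\begin{cor}[Tagged particle]
If the rates satisfy {\bf (A1)} and the initial gaps satisfy {\bf (A4)}, then for $z\ge0$,
\[
\pr\Big(\frac{\sigma_0(t)-\sigma_0(0)-ct}{t^{\alpha/(\alpha+1)}}>z\Big)\longrightarrow\exp\Big(-\frac{\kappa z^{\alpha+1}}{(\alpha+1)(\rho-\rho_c)}\Big).
\]
\end{cor}

This replaces the non-matching upper and lower bounds of \cite{GKS} by a limit. The last part of Theorem~\ref{theo:line} gives the joint law of the large gaps and of the numbers of cars between them, which is the platoon structure predicted in \cite{KF}.

\subsection{Symmetric jumps}

For simple random walk jumps the piles have size
\[
m=(2t)^{\frac{\alpha}{2\alpha+1}}\ \ (d=1),\qquad
m=\Big(\frac{\pi(\alpha+1)\,t}{\alpha\log t}\Big)^{\frac{\alpha}{\alpha+1}}\ \ (d=2),\qquad
m=(\gamma t)^{\frac{\alpha}{\alpha+1}}\ \ (d\ge3).
\]
On the line, coarsening up to length $L$ therefore takes time of order $L^{2+1/\alpha}$. This is the exponent that Barma and Jain~\cite{BJ} derived from local equilibrium for $\alpha>2$. Theorem~\ref{theo:line} shows that it governs the coarsening for all $\alpha>1$.

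\medskip
The rest of the paper contains the proofs. Section~\ref{sec:red} reduces the particle system to a competition that involves only the rates. Section~\ref{sec:conv} analyses this competition, first for $d\ge2$ and then for $d=1$. The appendix collects estimates on $\pi_\beta$.

\section{Reduction to a competition between sites}\label{sec:red}

\subsection{Preliminaries}

Throughout, $t$ is large, $\ell=\log t$ and $\eps=\ell^{-5}$. Constants $C$ do not depend on $t$, and $\|\cdot\|$ is the supremum norm. An event is \emph{very likely} if its complement has probability $O(t^{-k})$ for every $k$. The assumption $\alpha>1$ enters through the fact that
\begin{equation}\label{eq:key}
\frac{w^2}{t\Gamma}=hm=m^{1-1/\alpha}\quad\text{exceeds a positive power of $t$.}
\end{equation}

We work on the torus $\T$ of side $2\lceil t^2\rceil+1$. This is enough. Indeed, build the processes on $\T$ and on $\Z^d$ from the same data and the same Poisson clocks, each ring carrying a uniform mark and a jump direction. A discrepancy spreads only through rings within a bounded distance of it, and each clock has rate at most one. So it is very likely that the two processes, and their jump counts, agree on $[-t,t]^d$ up to time $t$.

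Let $Qf(x)=\sum_zp(z)f(x-z)$ and $\cL=I-Q$. Let $(X_k)$ be the walk with transition operator $Q$, with expectation $\mathbf E_x$ when started at $x$. For $K>0$ put
\[
G_K=(K^{-1}+\cL)^{-1}=\sum_{k\ge0}(1+1/K)^{-k-1}Q^k,\qquad G=G_w .
\]
The kernel $G_K$ is non-negative, is largest on the diagonal, and has row and column sums $K$. Moreover
\begin{equation}\label{eq:res}
\cL G_K=G_K\cL=I-G_K/K .
\end{equation}
The definition of $\Gamma$ is such that $G(0,0)\sim\Gamma$, by transience or by the local central limit theorem. For $d\ge2$ also $G_{bw}(0,0)\sim\Gamma$ for each fixed $b>0$. This holds on $\Z^d$ and on $\T$ alike, since $w\le t$. In particular $G(x,y)\le2\Gamma$.

The competition is defined by
\[
\psi_x=t(r_x-c),\qquad W(x)=\min_\tau\mathbf E_x\big[\theta\tau+\psi_{X_\tau}\big],\qquad M=\theta-\cL W,
\]
where $\tau$ ranges over stopping times of the walk. By the theory of optimal stopping on a finite set, $W=\min(\psi,\theta+QW)$. Hence
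\begin{equation}\label{eq:compl}
0\le W\le\psi,\qquad M\ge0,\qquad M_x=0\ \text{ unless }\ W(x)=\psi_x .
\end{equation}
If $\cL f\le\theta$, then $f(X_k)+\theta k$ is a submartingale. Therefore
\begin{equation}\label{eq:sub}
f\le\psi\ \text{ and }\ \cL f\le\theta\qquad\text{imply}\qquad f\le W .
\end{equation}

The goal of this section is the following form of \eqref{eq:heur}.

\begin{prop}[Reduction]\label{prop:red}
It is very likely that
\[
\|J(t)-ct-W\|\le w/\ell^2\qquad\text{and}\qquad\|\eta(t)-M\|\le3w/\ell^2 .
\]
\end{prop}

Obstacle problems such as \eqref{eq:compl} are familiar from fluid limits of finite queueing networks~\cite{CM} and from internal aggregation~\cite{LP}. The new features here are the precision, which is far below the fluid scale $t$, and the effective source $\rho-\rho_c$.

\begin{lem}\label{lem:Wbound}
It is very likely that $\|W\|\le2\ell^2w$.
\end{lem}

\begin{proof}
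Let $S=\{x\colon\psi_x\le\ell^2w\}$ and $n=\pr(0\in S)\sim\kappa\ell^{2\alpha}/m$. The value $f(x)=G\id_S(x)$ is a sum of independent terms in $[0,2\Gamma]$ with total mean $wn\sim\kappa\ell^{2\alpha}\Gamma$. By Chernoff's bound it is very likely that $wn/2\le f\le2wn$ everywhere. Outside $S$ we then have $\cL f=-f/w\le-n/2$, by \eqref{eq:res}. So $f(X_k)-nk/2$ is a submartingale up to the hitting time $\tau$ of $S$, which gives $\mathbf E_x\tau\le4w$. Thus $W\le4\theta w+\ell^2w$.
\end{proof}

We now construct the process from stacks of instructions, in the manner of Diaconis and Fulton~\cite{DF}. Each site $x$ has a Poisson clock of rate $r_x$ with independent uniform marks in $(0,1)$. It also has a stack of i.i.d.\ steps with law $p$. To \emph{topple} $x$ is to move one particle from $x$ by the first unused step in its stack. When the clock at $x$ rings with a mark at most $g(\eta_x)$, we topple $x$.

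For $U\colon\T\to\{0,1,\dots\}$, let $A_x(U)$ be the number of instructions leading to $x$ among the first $U_y$ at each site $y$. Put $\cN(U)=A(U)-QU$. Toppling each $y$ exactly $U_y$ times turns a configuration $\zeta$ into
\begin{equation}\label{eq:balance}
\zeta+A(U)-U=\zeta-\cL U+\cN(U).
\end{equation}

Call a non-negative i.i.d.\ field $(Y_x)$ \emph{tame} if $\E Y_0\le C$ and $\pr(Y_0>u/(\eps h))\le C\e^{-u/C}$ for all $u\ge0$. The initial state is tame, and so is the sum of a tame field and an independent Poisson field of bounded mean.

\begin{lem}[Concentration]\label{lem:conc}\
\begin{enumerate}[(a)]
\item If $Y$ is tame, it is very likely that $\|G(Y-\E Y_0)\|\le\eps^2w$.
\item Perform finitely many topplings in turn. Suppose that the decisions whether to continue and where to topple depend only on the instructions already used and on randomness independent of the stacks. Let $U_y$ be the number of topplings at $y$. It is very likely that either $\|U\|>2t$ or $\|G\cN(U)\|\le\eps^2w$.
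\end{enumerate}
\end{lem}

\begin{proof}
(a) Truncate $Y$ at $D=\ell^2/(\eps h)$. This very likely changes no value, and it changes the mean by less than any power of $1/t$. The terms $G(x,y)Y_y$ are now at most $2\Gamma D$, and their variances sum to at most $C\Gamma Dw$. Bernstein's inequality bounds the probability of a deviation $\eps^2w/2$ at $x$ by $2\exp(-\eps^4w/(C\Gamma D))$. As $w/(\Gamma D)=\eps hm/\ell^2$, the claim follows from \eqref{eq:key} and a union bound.

(b) Fix $x$ and let $f=G(x,\cdot)$. A toppling at $y$ with step $Z$ adds $f(y+Z)-\sum_zp(z)f(y+z)$ to $G\cN(U)(x)$. These are martingale differences bounded by $2\Gamma$. As long as $\|U\|\le2t$, their conditional variances sum to at most
\[
2t\sum_{y,z}p(z)\big(f(y+z)-f(y)\big)^2=4t\,\langle f,\cL^*f\rangle\le4t\,f(x)\le8t\Gamma ,
\]
because $\cL^*f=\id_{\{x\}}-f/w$. Freedman's martingale version of Bernstein's inequality~\cite{Fre} bounds the probability of a deviation $\eps^2w$ by $2\exp(-\eps^4w^2/(Ct\Gamma))$. Now use \eqref{eq:key} and a union bound.
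\end{proof}

\subsection{Comparison of initial states}

\begin{lem}[Monotonicity]\label{lem:mono}
Let two systems use the same clocks and stacks. At any time let $U,U'$ count the instructions used so far, possibly including some used before time zero. Let $\eta,\eta'$ be the configurations of the particles that are allowed to jump. Suppose that $U\le U'$ at time zero and that, for some fixed $\zeta$, at all times
\[
\eta\le\zeta+A(U)-U\qquad\text{and}\qquad\eta'\ge\zeta+A(U')-U' .
\]
Then $U\le U'$ at all times.
\end{lem}

\begin{proof}
The order can only break at a ring at a site $x$ with $U_x=U'_x$. Just before this ring $A_x(U)\le A_x(U')$, and hence $\eta_x\le\eta'_x$. As $g$ is non-decreasing, the second system topples $x$ whenever the first does.
\end{proof}

The next lemma shows that, to our precision, the flux depends on the initial state only through its mean. The toppling procedure in the proof is a version of the parking process, see~\cite{Park}.

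\begin{lem}[Rearrangement]\label{lem:rearr}
Let $\zeta,\zeta'$ be tame integer-valued fields, which may depend on the rates, with $\E\zeta_0\le\E\zeta'_0-\eps$. Given $r,\zeta,\zeta'$, the processes started from $\zeta$ and $\zeta'$ can be coupled so that their jump counts very likely satisfy $J^\zeta(t)\le J^{\zeta'}(t)+\eps w$ on all of $\T$.
\end{lem}

\begin{proof}
Start from $\zeta$, and repeatedly topple the first site $x$, in some fixed order, that holds more than $\zeta'_x$ particles. Stop when there is no such site, or when some site has been toppled $\lceil w\rceil$ times. Let $V_x$ count the topplings at $x$.

A site with $V_x>0$ ends with at least $\zeta'_x$ particles. By \eqref{eq:balance}, on $\{V>0\}$,
\[
\cL V\le\zeta-\zeta'+\cN(V)\le-\eps+e,\qquad\text{where }e=(\zeta-\E\zeta_0)-(\zeta'-\E\zeta'_0)+\cN(V).
\]
By Lemma~\ref{lem:conc} it is very likely that $\|Ge\|\le3\eps^2w$. Then \eqref{eq:res} shows that $f=V-Ge$ satisfies $\cL f\le-\eps+3\eps^2<0$ on $\{V>0\}$. At a maximum of $f$ we have $\cL f\ge0$, so $V$ vanishes there. It follows that $\|V\|\le2\|Ge\|\le6\eps^2w$. In particular the procedure stopped for the first reason, which means that $\zeta+A(V)-V\le\zeta'$.

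Run the process from $\zeta$ with the original stacks. Run the process from $\zeta'$ with the same clocks and with the instructions that the procedure did not use. These are again i.i.d.\ and independent of $r,\zeta,\zeta'$. With $U'=V+J^{\zeta'}$, the second configuration is
\[
\zeta'+A(U')-A(V)-J^{\zeta'}\ge\zeta+A(U')-U' .
\]
Lemma~\ref{lem:mono} gives $J^\zeta\le V+J^{\zeta'}$.
\end{proof}

\subsection{Upper bound on the flux}\label{sec:upper}

Given the rates, let $\xi$ have law $\bigotimes_x\pi_{(c-\eps h)/r_x}$, which is invariant on $\T$. By Lemma~\ref{lem:aux} the field $\xi$ is tame and $\E\xi_0=\rho_c+o(\eps)$. Add an independent Poisson field to obtain a field $\zeta'\ge\xi$ with mean $\rho+\eps$. Let $\eta'$ and $J'$ be the configuration and jump counts at time $t$ of the process started from $\zeta'$. By Lemma~\ref{lem:rearr} we may assume $J(t)\le J'+\eps w$.

Since $g$ is non-decreasing, the dynamics preserves stochastic order. So, on an extended probability space, $\eta'\ge\xi'$ for a field $\xi'$ with the same law as $\xi$. By \eqref{eq:balance},
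\[
\cL J'=\zeta'-\eta'+\cN(J')\le\theta+2\eps+e,\qquad\text{where }e=(\zeta'-\E\zeta'_0)-(\xi'-\E\xi_0)+\cN(J').
\]
The count $J'_x$ is at most the number of rings at $x$. Hence it is very likely that $J'_x\le r_xt+\ell\sqrt t$ for all $x$, and then, by Lemma~\ref{lem:conc}, that $\|Ge\|\le3\eps^2w$. By \eqref{eq:key} we have $\ell\sqrt t\le\eps^2w$. The function $f=J'-ct-Ge-\eps w$ therefore satisfies $f\le\psi$ and $\cL f\le\theta+3\eps$. As $\psi\ge0$, we can apply \eqref{eq:sub} to $f/(1+3\eps/\theta)$. We conclude that very likely
\begin{equation}\label{eq:up}
J(t)\le ct+(1+3\eps/\theta)W+3\eps w .
\end{equation}

\subsection{Lower bound on the flux}\label{sec:lower}

The idea is to hold the surplus back and release it at a constant rate. This can only slow the system down, and it turns the system into an open network with a known equilibrium.

We use the following classical result, see \cite[Chapter~2]{Kelly}. Consider an irreducible open network on a finite set. Site $x$ receives a Poisson stream of particles from outside and serves at rate $r_xg(\eta_x)$. Each served particle independently moves to another site or leaves, with fixed probabilities. Suppose that $\hat\phi$ solves the traffic equations, which say that $\hat\phi_x$ equals the external rate at $x$ plus the flow routed to $x$ from the outputs $\hat\phi_y$. If $\hat\phi_x<r_x$ for all $x$, then $\bigotimes_x\pi_{\hat\phi_x/r_x}$ is invariant. In this equilibrium the particles that leave the network from a given site form a Poisson process.

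Let $\bar\phi_x=\min(c+2\ell^2h,\,r_x-\eps h)$. Let $\zeta$ be the sum of a field with conditional law $\bigotimes_x\pi_{\bar\phi_x/r_x}$ and an independent Poisson field of mean $\theta-2\eps$. By Lemma~\ref{lem:aux}, $\zeta$ is tame and $\E\zeta_0\le\rho-\eps$. By Lemma~\ref{lem:rearr} we may assume $J(t)\ge J^\zeta(t)-\eps w$, so it suffices to bound $J^\zeta(t)$.

Fix rates for which $\|W\|\le2\ell^2w$, and fix a site $o$. Put $\lambda=\eps^2h/\Gamma$, $\sigma=(\theta-2\eps)/t$, and
\[
\phi=c+\frac{(1-3\eps/\theta)W-2\eps w}{t}-\lambda G(\cdot,o),\qquad\hat\phi=\phi+\lambda\id_{\{o\}} .
\]
Since $W\le\psi$ and $\lambda\le\eps^2h$, we have $c/2\le\phi\le\hat\phi\le\bar\phi$. From $\cL W\le\theta$ and \eqref{eq:res} we get
\[
t\cL\phi\le\theta-3\eps+2\eps^2-t\lambda\id_{\{o\}},\qquad\text{and hence}\qquad\hat\phi\le Q\phi+\sigma .
\]
So there are numbers $k_x\in[0,1)$ with
\begin{equation}\label{eq:traffic}
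\hat\phi_x=(1-k_x)\big(Q\phi(x)+\sigma\big).
\end{equation}

Consider the following network, started from $\bigotimes_x\pi_{\hat\phi_x/r_x}$. Particles immigrate at rate $\sigma$ at every site and jump as before. Each particle arriving at $x$, from outside or from another site, is deleted with probability $k_x$. Let $\tilde J$ be the jump counts at time $t$. The law $\pi_\beta$ is stochastically increasing in $\beta$. So the initial state together with all immigrants up to time $t$ can be coupled below $\zeta$. Lemma~\ref{lem:mono} then gives $\tilde J\le J^\zeta(t)$.

To estimate $\tilde J_o$, modify the network: each particle served at $o$ is \emph{removed} at once with probability $q=\lambda/\hat\phi_o$. (This probabilistic device corresponds to the tilted product measures used in \cite{HRS}.) The surviving output of each site $x$ is then $\phi_x$, so \eqref{eq:traffic} is the traffic equation of the modified network. That network is therefore in equilibrium. The removals are a thinning of its exit stream from $o$, and so they form a Poisson process of rate $q\hat\phi_o=\lambda$. The two networks agree until the first removal. Computing the probability of no removal in two ways gives, conditionally on the rates,
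\[
\E\big[(1-q)^{\tilde J_o}\,\big|\,r\big]=\e^{-\lambda t}.
\]
Let $n=t\hat\phi_o-\eps w$. Since $nq\le\lambda t\le\eps^2w$ and $q\ge\lambda$, Markov's inequality yields
\[
\pr(\tilde J_o\le n\mid r)\le\e^{-\lambda t+n(q+q^2)}=\e^{-q\eps w+nq^2}\le\e^{-\lambda\eps w/2}=\e^{-\eps^3hm/2}.
\]
The same bound holds for $J^\zeta_o(t)$, and the process started from $\zeta$ does not depend on $o$. Also $t\hat\phi_o\ge ct+(1-3\eps/\theta)W(o)-3\eps w$. By \eqref{eq:key}, Lemma~\ref{lem:Wbound} and a union bound over $o$, it is very likely that
\begin{equation}\label{eq:low}
J(t)\ge ct+(1-3\eps/\theta)W-5\eps w .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:red}]
By \eqref{eq:up}, \eqref{eq:low} and Lemma~\ref{lem:Wbound}, very likely $\|J(t)-ct-W\|\le C\eps\ell^2w\le w/\ell^2$. By \eqref{eq:balance},
\[
\eta(t)-M=\eta(0)-\theta-\cL\big(J(t)-ct-W\big)+\cN(J(t)).
\]
It is very likely that $\|\eta(0)\|\le\ell^2$. Since $\cN=(w^{-1}+\cL)G\cN$, Lemma~\ref{lem:conc}(b) shows that very likely $\|\cN(J(t))\|\le3\eps^2w$. This gives the second bound.
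\end{proof}

\section{Convergence of point processes and completion of the proofs}\label{sec:conv}

Only the rates are involved in $W$ and $M$. By {\bf (A1)} and \eqref{eq:scales},
\begin{equation}\label{eq:tail}
m\,\pr(\psi_0\le sw)\to\kappa s^\alpha\qquad\text{and}\qquad m\,\pr(\psi_0\le sw)\le Cs^\alpha\quad\text{for all }s\ge0 .
\end{equation}
Extend $\psi$ periodically to $\Z^d$. The Poisson limit theorem for triangular arrays shows that, vaguely in distribution on $\R^d\times[0,\infty)$,
\begin{equation}\label{eq:ppp}
\Pi_t=\sum_x\delta\Big(\frac{x}{m^{1/d}},\frac{\psi_x}{w}\Big)\Longrightarrow\Pi .
\end{equation}
It remains to express $W$ and $M$ through the points of $\Pi_t$.

\subsection{Contribution of sites inside the window}

In this and the next two subsections $d\ge2$. We first test the rule that stops at the first site with $\psi_x\le aw$.

\begin{lem}\label{lem:threshold}
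There are random variables $W^*\ge W(0)$ such that $W^*/w\to a$ in $L^q$ for every $q<\infty$.
\end{lem}

\begin{proof}
Let $\tau$ be the minimum of $\lceil t\rceil$ and the hitting time of $S=\{x\colon\psi_x\le aw\}$. Put $Z=\theta\tau+\psi_{X_\tau}$ and $W^*=\mathbf E_0Z\ge W(0)$. As $\psi\le t$, we have $Z\le aw+(\theta+1)\tau$. The walk cannot wrap around $\T$ by time $\lceil t\rceil$, so we regard it, and the kernels $G_K$ in this proof, as living on $\Z^d$. We now let $\pr$ average over the walk too.

Let $\cR_k$ be the set of sites visited up to time $k$, and $n=\pr(0\in S)\sim\kappa a^\alpha/m$. For $k<t$,
\[
\pr(\tau>k)=\E(1-n)^{|\cR_k|}.
\]
The law of large numbers for the range says that $|\cR_k|\,G_k(0,0)/k\to1$ in probability. See \cite[\S4]{Spi} for transient walks and \cite{DE,JP} for planar recurrent ones. Thus $|\cR_{sw}|/m\to s$, and $\tau/w$ converges in distribution to an exponential variable with rate $\kappa a^\alpha$.

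To bound moments, split the first $j^2w$ steps into $j$ blocks. Since $G_{jw}(0,0)\le C\sqrt j\,\Gamma$, each block independently visits at least $\sqrt j\,m/C$ sites with probability at least $\frac12$. Hence $\pr(\tau>j^2w)\le2^{-j}+\e^{-\sqrt j/C}$. So all moments of $Z/w$, and by Jensen's inequality all moments of $W^*/w$, are bounded.

Given that the walk stops in $S$, the value $\psi_{X_\tau}$ has the law of $\psi_0$ conditioned on $0\in S$. Its mean is asymptotic to $\frac{\alpha}{\alpha+1}aw$. Therefore
\[
\frac{\E W^*}{w}\longrightarrow\frac{\theta}{\kappa a^\alpha}+\frac{\alpha a}{\alpha+1}=a .
\]

For the second moment, $\E(W^*)^2=\E ZZ'$, where $Z'$ belongs to an independent walk in the same environment. We claim that, for fixed $s$,
\begin{equation}\label{eq:inter}
\E|\cR_{sw}\cap\cR'_{sw}|=\sum_y\pr(y\in\cR_{sw})^2=o(m).
\end{equation}
For a transient walk in dimension $d\ge2$, the probability of ever hitting $y$ tends to zero as $|y|\to\infty$, see \cite[\S24]{Spi}. As $\sum_y\pr(y\in\cR_{sw})=O(m)$, the claim follows in this case. For a planar recurrent walk, $\pr(y\in\cR_{sw})\le\e^sG(0,y)/G(0,0)$. The bound $Q^k(0,y)\le C/(1+k)$ gives
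\[
\sum_yG(0,y)^2\le\sum_{j,k\ge0}\frac{C(1+1/w)^{-j-k}}{1+\max(j,k)}=O(w).
\]
So the sum in \eqref{eq:inter} is $O(w/\Gamma^2)=o(m)$.

Now resample the environment of the second walk on the whole range $\cR_{sw}$ of the first. By \eqref{eq:inter}, with probability tending to one neither the old nor the new environment has a point of $S$ in $\cR_{sw}\cap\cR'_{sw}$. On $\{\tau,\tau'\le sw\}$ the value $Z'$ is then unchanged. Letting $s\to\infty$ shows that $Z/w$ and $Z'/w$ are asymptotically independent. By the moment bounds, $\E(W^*)^2/w^2\to a^2$. Hence $W^*/w\to a$ in $L^2$, and so in every $L^q$.
\end{proof}

\subsection{Contribution of sites outside the window}

We next bound each pile from above. Conservation of mass then forces equality, and leaves no mass for sites outside the window. Put $M^*_x=m\,(a-\psi_x/w)_+$.

\begin{lem}\label{lem:piles}
We have $\E|M_0-M^*_0|\to0$, and $W(0)/w\to a$ in probability.
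\end{lem}

\begin{proof}
Translation invariance gives $\E M_0=\theta$. By \eqref{eq:tail}, $\E M^*_0\to\kappa a^{\alpha+1}/(\alpha+1)=\theta$.

Fix $b>0$ and let $K=bw$. By \eqref{eq:res}, $W=\theta K-G_KM+G_KW/K$. Put
\[
Y=\theta b+\frac{G_KW(0)}{Kw}.
\]
Since $M\ge0$, we get $G_K(0,0)M_0\le wY-W(0)$. By \eqref{eq:compl}, $M_0=0$ unless $W(0)=\psi_0$. Writing $\chi=G_K(0,0)/\Gamma$, which tends to one, we obtain
\begin{equation}\label{eq:layer}
\chi M_0\le m\,(Y-\psi_0/w)_+=m\int_0^\infty\id\{\psi_0\le sw,\ Y>s\}\,\di s .
\end{equation}
The variable $Y$ is non-decreasing in each $\psi_x$. By Harris's inequality,
\begin{equation}\label{eq:harris}
\pr(\psi_0\le sw,\ Y>s)\le\pr(\psi_0\le sw)\,\pr(Y>s).
\end{equation}
The kernel $G_K/K$ is stochastic, so $\E\varphi(Y)\le\E\varphi(\theta b+W(0)/w)$ for convex $\varphi$.

The part of the integral in \eqref{eq:layer} with $s\le a$ contributes at most $M_0^*$. By \eqref{eq:tail} and \eqref{eq:harris},
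\[
\E(\chi M_0-M_0^*)_+\le C\int_a^\infty s^\alpha\,\pr(Y>s)\,\di s\le C\,\E\Big(\big(\theta b+W(0)/w\big)^{\alpha+1}-a^{\alpha+1}\Big)_+ .
\]
By Lemma~\ref{lem:threshold} the upper limit of the right side is at most $C((a+\theta b)^{\alpha+1}-a^{\alpha+1})$. Letting $b\downarrow0$ gives $\E(M_0-M_0^*)_+\to0$. Both means tend to $\theta$, so $\E|M_0-M_0^*|\to0$.

Now take expectations in \eqref{eq:layer}. For $s\le\ell$ we have $m\,\pr(\psi_0\le sw)\le(\kappa+o(1))s^\alpha$ uniformly. The range $s>\ell$ contributes $o(1)$, since $Y$ has bounded moments. Thus
\[
\theta\le\frac{\kappa}{\alpha+1}\,\liminf_{t\to\infty}\E\big(\theta b+W(0)/w\big)^{\alpha+1}.
\]
Letting $b\downarrow0$ gives $\liminf\E(W(0)/w)^{\alpha+1}\ge a^{\alpha+1}$. Together with $W(0)\le W^*$ and Lemma~\ref{lem:threshold}, this forces $W(0)/w\to a$ in probability.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:main} and Corollary~\ref{cor:main}}

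For $d\ge2$ we have $\Gamma=O(\ell)$, so $w/\ell^2=o(m)$. Fix $L>0$. There are $O(m)$ sites with $|x|\le Lm^{1/d}$, so by Lemma~\ref{lem:piles} the sum of $|M_x-M_x^*|$ over these sites has mean $o(m)$. With Proposition~\ref{prop:red} this gives
\[
\max_{|x|\le Lm^{1/d}}\Big|\frac{\eta_x(t)}{m}-\Big(a-\frac{\psi_x}{w}\Big)_+\Big|\longrightarrow0\quad\text{in probability.}
\]
In particular, for each $z>0$, with probability tending to one every such site with $\eta_x(t)\ge zm$ has $\psi_x<aw$. Since $\psi_x/w=(r_x-c)/h$, Theorem~\ref{theo:main} follows from \eqref{eq:ppp}.

Part (i) of the corollary follows from Proposition~\ref{prop:red} and Lemma~\ref{lem:piles}. For (ii), let $f$ be a Lipschitz function that vanishes near zero. Very likely $\eta_0(t)=M_0+o(m)$, and the complementary event is negligible because both variables have second moment $O(t^2)$. Also $\pr(M_0>z'm)\le\theta/(z'm)$ for each $z'>0$. Hence
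\[
m\,\E f(\eta_0(t)/m)=m\,\E f(M_0/m)+o(1)=m\,\E f(M^*_0/m)+o(1)\longrightarrow\int_0^af(a-s)\,\kappa\alpha s^{\alpha-1}\,\di s .
\]
Approximating $y\id\{y>z\}$ from above and below by such functions gives the limit
\[
\kappa\alpha\int_0^ay(a-y)^{\alpha-1}\id\{y>z\}\,\di y=\theta\,\pr(aB>z).\tag*{$\Box$}
\]

\subsection{Proof of Theorem~\ref{theo:line}}

We regard the walk as moving on $\Z$ in the periodic environment. By Skorokhod's representation we may assume, along any sequence of times, that \eqref{eq:ppp} holds almost surely. We first show that $W(\lfloor um\rfloor)/w\to\cW(u)$, locally boundedly, at every $u$ that is not one of the $u_i$.

Let $v>0$. Then $\gamma=v$ and $w=m/v$. Wald's identity gives
\[
W(x)=\min_\tau\mathbf E_x\big[\psi_{X_\tau}+\theta(x-X_\tau)/v\big],
\]
where the minimum is over integrable stopping times. Put $\mu_j(x)=\min_{y\le x+j}(\psi_y+\theta(x-y)/v)$. The walk visits every $y\le x$, so $W(x)\le\mu_0(x)$. The maximum of $X_k-x$ has an exponential tail, so $W(x)\ge(1-o(1))\mu_{\ell^2}(x)-o(1)$. For $x=\lfloor um\rfloor$ both minima, divided by $w$, are eventually determined by the points of $\Pi_t$ in a compact set. They converge to $\cW(u)$ unless $u$ is one of the $u_i$. The upper bound is locally bounded.

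Let $v=0$. Then $w=m^2/2$. For integrable $\tau$ we have $\mathbf E_xX_\tau=x$ and $\mathbf E_xX_\tau^2=x^2+\mathbf E_x\tau$, so
\[
W(x)+\theta x^2=\min_\tau\mathbf E_x\big[\psi_{X_\tau}+\theta X_\tau^2\big].
\]
The right side is the greatest convex minorant of $y\mapsto\psi_y+\theta y^2$. One inequality is Jensen's, and the other follows by stopping at the exit from an interval. After rescaling, this is the convex minorant of the points $(u,s+2\theta u^2)$ with $(u,s)$ in $\Pi_t$.

On each bounded interval these minorants are non-negative and eventually bounded, because $\Pi$ has points on both sides of the interval. By convexity their slopes are locally bounded as well. A line of bounded slope and intercept meets the region above the parabola in a bounded set. So on a bounded interval the minorants are determined by the points in a fixed compact set. They therefore converge locally uniformly to $\Phi$, and $\Phi$ is piecewise linear.

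In both cases Proposition~\ref{prop:red} now gives the convergence of the flux. For the mass, let $f$ be smooth with compact support and put $f_m=f(\cdot/m)$. By \eqref{eq:balance},
\[
\frac{\langle f_m,\eta(t)\rangle}{m}=\frac{\langle f_m,\eta(0)\rangle}{m}-\frac1m\Big\langle w\cL^*f_m,\frac{J(t)-ct}{w}\Big\rangle+\frac1m\Big\langle f_m+w\cL^*f_m,\frac{G\cN(J(t))}{w}\Big\rangle .
\]
By Taylor's formula, $-w\cL^*f_m(x)$ equals $f'(x/m)+o(1)$ if $v>0$, and $\frac14f''(x/m)+o(1)$ if $v=0$, uniformly in $x$. The first term tends to $\rho\int f$ by the law of large numbers. The last term tends to zero by Lemma~\ref{lem:conc}(b). So the rescaled mass converges to $\rho\,\di u-\cW'$ if $v>0$, and to $\rho\,\di u+\frac14\cW''$ if $v=0$, with derivatives in the sense of distributions. Both are equal to $\rho_c\,\di u+\mathcal M$.

Finally let $v>0$. The same summation by parts, applied to $M=\theta-\cL W$, shows that $m^{-1}\sum_xM_x\delta(x/m)\to\mathcal M$. By \eqref{eq:compl}, $M_x$ vanishes unless $\psi_x=W(x)$, and $W=O(w)$ on bounded windows. The sites with $M_x>0$ in such a window are therefore points of $\Pi_t$ in a compact set, and their rescaled positions stay apart. Hence each atom of $\mathcal M$ is the limit of a single value $M_x/m$, and all other values are $o(m)$. As $\|\eta(t)-M\|=o(m)$ very likely, by Proposition~\ref{prop:red}, the last assertion follows.\hfill$\Box$

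\section{Appendix: an auxiliary lemma}

\begin{lem}\label{lem:aux}
We have $\rho_c<\infty$. Let $\varphi$ be a measurable function with $|\varphi(r)-c|\le2\ell^2h$ and $\varphi(r)\le r-\eps h$ for all $r\in(c,1]$. Then a field with conditional law $\bigotimes_x\pi_{\varphi(r_x)/r_x}$ given the rates is tame, and its mean is $\rho_c+o(\eps)$.
\end{lem}

\begin{proof}
By {\bf (A2)}, $g(n)\ge(1+\beta)/2$ for $n\ge C/(1-\beta)$. For these $n$,
\[
\frac{\pi_\beta(n)}{\pi_\beta(n-1)}=\frac{\beta}{g(n)}\le1-\frac{1-\beta}2 .
\]
Hence $\pi_\beta$ gives mass at most $C\e^{-u/2}$ to the values above $u/(1-\beta)$. So $R(\beta)\le C/(1-\beta)$, and the variance $\beta R'(\beta)$ is at most $C/(1-\beta)^2$. Since $1-\varphi(r)/r\ge\eps h$, this also gives the tail bound required for tameness.

Put $s=r_0-c$ and $h'=2\ell^2h$, and fix $0<b<\min(1,\alpha-1)$. By {\bf (A1)}, $\E s^{-1-b}<\infty$. As $R(c/r_0)\le C/s$, we get $\rho_c<\infty$. If $s\ge2h'$, the mean value theorem gives
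\[
\big|R(\varphi(r_0)/r_0)-R(c/r_0)\big|\le Ch'/s^2\le C(h')^bs^{-1-b}.
\]
If $s<2h'$, which has probability at most $C(h')^\alpha$, then $R(c/r_0)\le C(h')^bs^{-1-b}$ and $R(\varphi(r_0)/r_0)\le C/(\eps h)$. The mean of the field thus differs from $\rho_c$ by at most $C(h')^b+C(h')^\alpha/(\eps h)$. This is bounded by a negative power of $t$, because $\alpha>1$.
\end{proof}

\end{document}
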